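# Equivalence of Copyful Streaming String Transducers on Infinite Words Is Decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A streaming string transducer (SST) is *copyful* if it may duplicate the contents of its registers. Equivalence is known to be decidable for copyful SSTs on finite words and for copyless SSTs on infinite words. We prove that it is decidable for copyful SSTs on infinite words, with no restriction on how fast the outputs grow or how far one machine runs ahead of the other. The proof has two parts. We show that linear identities between the generating series of two morphic words are *decidable*. We then show that these identities are *complete*: added to Peano arithmetic, they prove every system of the infinite word equations at hand equivalent to a finite subsystem. As a consequence, one can also decide whether two S-adic constructions agree along every directive sequence in an ω-regular set.

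## 1 Introduction

Streaming string transducers read their input once and assemble their output in finitely many registers [2]. Filiot, Jecker, Löding and Winter [14] explained why two such machines can be equivalent: their runs must stay within a bounded delay of each other, and a finite automaton can check this. Their notion later led to the decomposition of finite-valued SSTs [13]. Their proofs require that registers are never copied, and their paper ends by asking what remains true without this restriction. We study the copyful model on infinite inputs, and answer the following question positively:

> *Can one decide whether two copyful SSTs produce the same output on every infinite input?*

**Finite words.** On finite words, copyful SSTs correspond to HDT0L systems [15], whose equivalence is decidable [9, 18]. Every suffix of the input imposes a word equation on the current register contents. By Ehrenfeucht's compactness property [1], finitely many of these equations imply the others. Makanin's algorithm, or a computation with polynomial ideals, tells when enough of them have been collected.

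**Infinite words.** Alur, Filiot and Trivedi [3] defined SSTs on infinite words and decided equivalence in the copyless case. With copying, a one-letter input alphabet already yields the equality problem for morphic words. That problem was solved for pure morphic words by Culik and Harju [8] and for primitive morphisms by Durand [11], and its general case is listed as open in [24].

Larger input alphabets bring a further difficulty. Suppose that a first phase of the input loads the same two words into the registers $X,Y$ of machines $T_1$ and $T_2$. In a second phase, $T_j$ performs the Thue–Morse step $(X,Y):=(XY,YX)$ whenever it reads the letter $j$. In a last phase, both perform this step forever and output $X$. The machines are equivalent, yet the input can put either of them any number of steps ahead. The equations to be checked are between infinite words, and no fixed shift aligns their two sides.

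**Contributions.** Our main result is the following.

**Theorem 1.** *Equivalence of deterministic copyful SSTs on infinite words is decidable.*

We follow the compactness strategy. The difficulty is to *recognize* a sufficient finite set of equations. We first decide a family of linear identities between power series (Theorem 2). We then show that, with these identities as axioms, some finite set of equations is provably sufficient (Theorem 3). The algorithm searches for such a proof, and we obtain no complexity bound.

**Horizons.** Consider register contents whose lengths tend to infinity at different rates. An infinite word over the registers has a *horizon*, up to which its value is described by boundedly many register occurrences. When the two sides of an equation have the same horizon, a counting argument shows that the equation holds for a formal reason. When they do not, the side with the earlier horizon is imitated by the contents of longer registers. Finitely many registers can imitate only finitely many independent infinite words. Lemma 4 makes this precise.

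**Related ideas.** Treating word equations as linear equations over polynomials, one length vector at a time, is due to Saarela [22]. Our counting argument is a version of the auxiliary function step in Mahler's method [21]. Lemma 4 was suggested by the finiteness of the number of orbits of directions in real trees [16]. Lemma 6 is a statement of Cobham type, in the line of [10, 12], and its proof uses a stabilization argument familiar from the dynamical Mordell–Lang problem [4].

## 2 Preliminaries

**Streaming string transducers.** An SST consists of a deterministic finite automaton and finitely many registers, initially empty. Each transition updates every register by an arbitrary word over the registers and the output letters. Some sets of states are *accepting*. Each accepting set $F$ comes with a word $O_F$ over the registers, and every transition between states of $F$ rewrites $O_F$ into a word that begins with $O_F$.

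An infinite input is accepted if the set $F$ of states visited infinitely often is accepting. The content of $O_F$ then eventually only grows, and its limit is the output. A finite limit is padded with $\#^\omega$, for a fresh letter $\#$. This is the model of [3] without the copyless restriction. Two SSTs are *equivalent* if they accept the same inputs and produce the same outputs.

**Series.** We identify the output letters, including $\#$, with distinct positive integers. For a finite or infinite output word $z$, let $[z]=\sum_j z_jt^j$.

Let $R=\mathbb Z[S_1,\dots,S_r,t]$, where $r\ge0$ varies with the context, and let $\mathbb F$ be its fraction field. A *monomial* is a product of integer powers of the variables. The degree $\deg$ and the valuation $v$ always refer to $t$ alone. A nonzero Laurent polynomial $f$ satisfies
$$v(f)\le\deg f.\tag{1}$$

A *weighting* of an alphabet gives each letter $u$ a monomial $m_u\in R$ of positive degree and a polynomial $c_u\in R$. We extend $m$ multiplicatively to finite words. The *form* and the *value* of a finite or infinite word $z$ are
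$$\langle z\rangle=\sum_j m(z_0\cdots z_{j-1})\,z_j,\qquad \operatorname{val}(z)=\sum_j m(z_0\cdots z_{j-1})\,c_{z_j}.$$
The form is a vector of series indexed by the letters, and depends only on $m$. If $h$ is a nonerasing morphism to output words, the weighting $m_u=t^{|h(u)|}$, $c_u=[h(u)]$ gives $\operatorname{val}(z)=[h(z)]$.

**Terms and equations.** Fix a nonerasing morphism $\sigma:A^*\to A^*$ and nonempty words $w_1,w_2\in A^*$. For $j=1,2$ put
$$W_j=w_j\,\sigma(w_j)\,\sigma^2(w_j)\cdots .$$
A *term* over a finite set $X$ is an infinite word $u\,\varphi(W_j)$, where $u\in X^*$ and $\varphi:A^*\to X^*$ is nonerasing. An *equation* is a pair $(x,y)$ of terms. An *assignment* is a nonerasing morphism $h$ from $X^*$ to output words. It *satisfies* $(x,y)$ if $h(x)=h(y)$.

**Models of arithmetic.** Terms are primitive recursive sequences, and so are the coefficients of the series above. Statements about them are therefore sentences of Peano arithmetic (PA). In a model of PA, an *internal* word or polynomial is one coded in the model. An internal series is a sequence of internal coefficients definable with parameters.

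We use only the following facts, each provable in PA by routine induction:

- Internal series form an integral domain, $v$ is a valuation on it, and (1) holds.
- Substituting $t^{n_j}$ for $S_j$, with $n_j\geq0$, is a ring homomorphism.
- Forms and values obey the evident rules for concatenation and for images under morphisms.

Objects not called internal are standard, and all our linear algebra has standard finite size.

Let $\Gamma$ be the ordered group of integers of the model. The *scale* of a positive $L\in\Gamma$ is the convex subgroup
$$\mathcal O=\{x\in\Gamma: |x|\le CL\text{ for some standard }C\}.$$
A series is *negligible* at this scale if its valuation exceeds every element of $\mathcal O$.

## 3 Identities and provable consequence

An *identity* is a statement
$$F_0+F_1+\dots+F_s=0$$
in $\mathbb Z[S_1,\dots,S_r][[t]]$. Here $F_0\in R$, and each *summand* $F_i$ with $i\ge1$ is the value of $W_1$ or $W_2$ under its own weighting. Multiplying a summand by an element of $R$ gives a summand, since this only changes the $c_u$.

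**Theorem 2 (Decidability).** *Given $\sigma,w_1,w_2$ and an identity, one can decide whether the identity is true.*

Let $\mathsf T$ be PA together with all true identities. Every theorem of $\mathsf T$ is true. By Theorem 2, the theorems of $\mathsf T$ can be enumerated, uniformly in $\sigma,w_1,w_2$.

**Theorem 3 (Completeness).** *Every set $\mathcal E$ of equations over $X$ has a finite subset $\mathcal E_0$ with the following property. For each $E\in\mathcal E$, the theory $\mathsf T$ proves that every assignment satisfying $\mathcal E_0$ satisfies $E$.*

Without the requirement of provability, this would follow from Noetherianity of power series rings. Provability is what turns compactness into an algorithm in Section 5.

## 4 Completeness and decidability

### 4.1 Completeness

**Cells.** A *cell* consists of a vector $\ell^0\in\mathbb N_{>0}^X$, vectors $\ell^1,\dots,\ell^r\in\mathbb N^X$, and a set $\mathcal P\subseteq R^X$ that is linearly independent over $\mathbb F$. Forms are computed with the monomials
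$$m_u=t^{\ell^0_u}\prod_j S_j^{\ell^j_u}.$$

Given $n_1,\dots,n_r\in\mathbb N$, we *specialize* a vector $g$ of series by substituting $t^{n_j}$ for $S_j$. Call the result $\hat g$. Given also an assignment $h$, the *value* of $g$ is $\sum_u\hat g_u[h(u)]$. The tuple $(h,n_1,\dots,n_r)$ is a *point* of the cell if $|h(u)|=\ell^0_u+\sum_jn_j\ell^j_u$ for all $u$ and every vector of $\mathcal P$ has value zero.

The *form of an equation* $(x,y)$ is $\langle x\rangle-\langle y\rangle$. A point satisfies the equation exactly when this form has value zero.

Let $\mathbb L$ be the fraction field of $\mathbb Z[S_1,\dots,S_r][[t]]$. Let $U$ be $\mathbb L^X$ modulo the $\mathbb L$-span of $\mathcal P$. We regard $U$ as a vector space over the smaller field $\mathbb F$. We will use the following observation.

> $(\star)$ Every $\mathbb F$-linear relation in $U$ between forms of terms and vectors of $R^X$ holds, for the corresponding internal series, in every model of $\mathsf T$.

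Indeed, choose a basis of the orthogonal complement of $\mathcal P$ consisting of vectors in $R^X$. A vector is zero in $U$ exactly when its scalar products with this basis vanish. After clearing denominators, each of these conditions is a true identity.

**Generic points.** A *degeneracy* is a condition of one of two kinds:

- (a) $b_0+\sum_jb_jn_j=0$, for a nonzero $(b_0,\dots,b_r)\in\mathbb Z^{r+1}$;
- (b) $p$ has value zero, for some $p\in R^X$ outside the $\mathbb F$-span of $\mathcal P$.

A point in a model of $\mathsf T$ is *generic* if it satisfies no degeneracy. The key lemma says that, for equations with a generic solution, independence over rational functions implies independence over series.

**Lemma 4.** *Suppose that a generic point, in a model of $\mathsf T$, satisfies equations whose forms $g_1,\dots,g_s$ are $\mathbb F$-linearly independent in $U$. Then the matrix whose rows are the specializations of the vectors of $\mathcal P$ and of $g_1,\dots,g_s$ has rank $|\mathcal P|+s$.*

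The proof is in Appendix B. We first derive the completeness theorem.

*Proof of Theorem 3.* We prove the statement for the points of each cell, by lexicographic induction on $(r,|X|-|\mathcal P|)$. The theorem is the case where $\ell^0=(1,\dots,1)$, the other $\ell^j$ are the unit vectors, and $\mathcal P=\emptyset$.

The statement holds for the points that satisfy any one given degeneracy. In case (b), they lie in the cell obtained by adding $p$ to $\mathcal P$. In case (a), the solutions in $\mathbb N^r$ form a finite union of linear sets with linearly independent periods [17], hence with fewer than $r$ periods each. This covering is a Presburger sentence, so PA proves it. The points are therefore provably covered by finitely many cells with smaller $r$.

Choose equations $E_1,E_2,\ldots\in\mathcal E$ whose forms are $\mathbb F$-independent in $U$. Stop when the family is maximal or has $|X|+1$ members, and let $s$ be its size. By Lemma 4 and first-order compactness, there are finitely many degeneracies for which $\mathsf T$ proves:

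> Every point satisfying $E_1,\dots,E_s$ satisfies one of these degeneracies, or the matrix of Lemma 4 has rank $|\mathcal P|+s$ at that point.

Let $\mathcal E_0$ consist of $E_1,\dots,E_s$ and the finite sets that induction provides for these degeneracies. Only the second alternative remains to be treated. It is impossible if $s=|X|+1$.

Otherwise the family is maximal. Let $g$ be the form of some $E\in\mathcal E$. Then $g$ is an $\mathbb F$-combination of $g_1,\dots,g_s$ in $U$. By $(\star)$, in every model of $\mathsf T$ the matrix with rows $\mathcal P,g_1,\dots,g_s,g$ has no nonzero minor of order $|\mathcal P|+s+1$. This remains so after specialization.

At a point where the first $|\mathcal P|+s$ specialized rows are independent, $\hat g$ is therefore a combination of them. These rows have value zero, so $g$ has value zero. The argument applies in every model of $\mathsf T$, so $\mathsf T$ proves its conclusion. ∎

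### 4.2 Decidability of identities

Each summand is produced block by block, the $n$th block being $\sigma^n(w_j)$. In Appendix C we call two summands *commensurable* if their blocks can be made to advance at the same pace by replacing $\sigma$ with suitable powers. We prove two lemmas there.

**Lemma 5.** *The true identities whose summands are pairwise commensurable can be enumerated.*

**Lemma 6.** *If the summands of a true identity are not pairwise commensurable, then the sum of some nonempty proper subset of them belongs to $\mathbb F$.*

*Proof of Theorem 2.* False identities can be enumerated by computing coefficients.

Suppose that a proper subsum $H$ of a true identity equals $b'/b$, with $b,b'\in R$ and $b\neq0$. Then the identity follows from two true identities with fewer summands. One is $bH-b'=0$. The other is obtained by multiplying the original by $b$ and replacing $bH$ with $b'$.

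By Lemma 6, every true identity reduces in this way to finitely many identities covered by Lemma 5. Searching for such a reduction enumerates the true identities. ∎

## 5 Applications of completeness and decidability

**Equivalence.** We now prove the main theorem.

*Proof of Theorem 1.* The domains of the two machines are ω-regular, so we first check that they are equal.

Form the product automaton, and record in its states which registers are nonempty. For a state $q$, let $X_q$ consist of the nonempty registers of both machines and of the output letters, regarded as constant registers. After the empty registers are deleted, a transition from $q$ to $q'$ gives a nonerasing morphism $X_{q'}^*\to X_q^*$. A path $\pi$ gives the composite morphism $\varphi_\pi$. An input word $u$ leading to $q$ gives an assignment $h_u$ of $X_q$.

Consider each set $\Delta$ that is the set of transitions taken infinitely often by some accepting run. Fix a state $q$ visited by $\Delta$, and a word $y$ labelling a cycle at $q$ that uses exactly the transitions of $\Delta$. It suffices to compare the outputs on the inputs $uy^\omega$, where $u$ leads to $q$. To see this, let $\alpha$ be an accepted input with transition set $\Delta$, and let $u$ range over its prefixes leading to $q$. For each machine, the output on $uy^\omega$ converges to the output on $\alpha$. This includes padded outputs, because $\Delta$ determines whether nonempty words are appended infinitely often.

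Fix $\Delta,q,y$. Let $\sigma$ be the morphism of the cycle on $A=X_q$, and let $O_1,O_2\in A^*$ be the output words of the two machines. Then $\sigma(O_j)=O_jw_j$ for some word $w_j$. If $w_j$ is empty, replace it by $\#$. The output of machine $j$ on $uy^\omega$ is $h_u(O_jW_j)$. We must decide whether every such $h_u$ satisfies
$$E=(O_1W_1,\;O_2W_2).$$

For a state $q'$, let $\mathcal E^N_{q'}$ consist of the equations $\varphi_\pi(E)$, where $\pi$ is a path from $q'$ to $q$ of length at most $N$. Apply Theorem 3 to $\bigcup_N\mathcal E^N_{q'}$ for each $q'$. It yields an $N$ for which $\mathsf T$ proves:

> For every state $q'$, every assignment satisfying $\mathcal E^N_{q'}$ satisfies $\mathcal E^{N+1}_{q'}$.

We find such an $N$ by enumerating proofs, and the statement is then true.

It follows that $\mathcal E^j_{q'}$ implies $\mathcal E^{j+1}_{q'}$ for every $j\ge N$. Indeed, write a path of length $j+1$ as $\pi'\pi''$ with $|\pi''|=N+1$, and apply the statement to the assignment $h\varphi_{\pi'}$.

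So it is enough to test the initial assignment against the finitely many equations $\mathcal E^N_{q_0}$, where $q_0$ is the initial state. Each test is an identity, decidable by Theorem 2. ∎

**Nondeterminism and S-adic words.** A nondeterministic SST is *functional* if every input has at most one output.

**Corollary 7.** *Functionality of nondeterministic copyful SSTs on infinite words is decidable, and so is equivalence of functional ones.*

*Proof.* Pairs of accepting runs on a common input form an ω-regular language. Consider two deterministic SSTs with this domain, one simulating the first run and one the second. Their equivalence expresses functionality. For two functional machines, apply the same construction to one run of each, and compare the domains. ∎

**Corollary 8.** *Let $(\sigma_s)$ and $(\tau_s)$ be finite families of endomorphisms, over the same index set, such that $\sigma_s(a)$ begins with $a$ and $\tau_s(b)$ begins with $b$. Let $f,g$ be morphisms. Given an ω-regular set of index sequences, it is decidable whether all its members $s_1s_2\cdots$ satisfy*
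$$\lim_n f\sigma_{s_1}\cdots\sigma_{s_n}(a)=\lim_n g\tau_{s_1}\cdots\tau_{s_n}(b).$$

*Proof.* Each side is computed by an SST with one register per letter. ∎

With a single index, this is the equality problem for morphic words.

**Other questions.** Our argument gives neither a complexity bound nor a regular delay measure in the sense of [14]. It also leaves open whether finite valuedness of copyful SSTs is decidable.

## Appendix A. Gaps and lifting

Let $\mathfrak G$ be a finitely generated torsion-free abelian group, whose elements we call monomials. Let $\omega:\mathfrak G\to\mathbb R$ be a homomorphism, called the *weight*. Give each letter of a finite alphabet a monomial of nonnegative weight.

A formal sum of monomials is *admissible* if it is a $\mathbb Z[\mathfrak G]$-combination of entries of forms $\langle z\rangle$, where each $z$ is finite or contains letters of positive weight infinitely often. An admissible sum has finitely many terms below any given weight.

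**Lemma 9 (Gap).** *Let $\phi_1,\dots,\phi_s$ be admissible and let $C$ be a positive integer. There are an integer $D$ and a nonzero $Q\in\mathbb Z[\mathfrak G]$, with all weights in $[0,D-C]$, such that no $Q\phi_j$ has a monomial of weight in $(D,D+C]$.*

*Proof.* Let $\Omega$ be the additive monoid generated by the weights of the letters, and let $N(x)=|\Omega\cap[0,x]|$. The function $N$ is polynomially bounded. All weights in the $\phi_j$ lie in $E+\Omega$, for some nonempty finite set $E$. Choose an integer $B\ge C+\max_{e\in E}|e|$.

The elements of $\mathbb Z[\mathfrak G]$ of any one attainable weight form a free module of rank one over the domain $\mathbb Z[\ker\omega]$. Take one unknown in this domain for each weight in $\Omega\cap[0,D-C]$. This gives at least $N(D-B)$ unknowns for $Q$. The gap condition consists of at most
$$s|E|\,\big(N(D+B)-N(D-B)\big)$$
homogeneous linear equations. For some large $D$ this number is less than $N(D-B)$, since otherwise $N$ would grow exponentially. The system then has a nonzero solution. ∎

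For the next lemma, work in a model of PA, and let $\mathcal O$ be the scale of $L$. Weight an alphabet by internal monomials $m_u$ and internal polynomials $c_u$, all with degrees in $\mathcal O$. Let $\mathfrak G$ be a finitely generated group of internal monomials with degrees in $\mathcal O$, containing the $m_u$. Let $\Bbbk$ be the fraction field of $\mathbb Z[\mathfrak G]$.

**Lemma 10 (Lifting).** *Let $g$ be a $\Bbbk$-combination of forms of words. Assume that each infinite word involved contains infinitely often a letter $u$ such that $\deg m_u$ has scale $\mathcal O$. If the value of $g$ is negligible, then $g$ vanishes formally, modulo the $\Bbbk$-linear relations between the $c_u$.*

*Proof.* Choose a $\Bbbk$-basis $\gamma_1,\dots,\gamma_s$ of the span of the $c_u$ among the $c_u$ themselves. Express $g$ in this basis and clear denominators, obtaining $\sum_j\phi_j\gamma_j$. Its value is still negligible. The claim is that every $\phi_j$ is the zero formal sum.

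Define $\omega(\mu)$ as the standard part of $\deg(\mu)/L$. The $\phi_j$ are admissible. Suppose that $\phi_1\neq0$. Choose a standard $B$ with $\deg\gamma_j\le BL$ for all $j$. Apply Lemma 9 with an integer $C>B+2$ that also exceeds the least weight in $\phi_1$. Let $A_j$ be the part of $Q\phi_j$ of weight at most $D$, and put $\rho=\sum_jA_j\gamma_j$. Then
$$\deg\rho\le(D+B+1)L.$$

Replace each infinite word by a long standard prefix. The resulting error can be given valuation larger than any prescribed standard multiple of $L$. So the gap shows that $\rho$ differs from $Q$ times the value of $\sum_j\phi_j\gamma_j$ by a series of valuation at least $(D+C-1)L$. That product is negligible, hence
$$v(\rho)\ge(D+C-1)L.$$

By (1), $\rho=0$. The independence of the $\gamma_j$ gives $A_1=0$. But the lowest component of $Q\phi_1$ is the product of the lowest components of $Q$ and $\phi_1$. It is nonzero and has weight at most $D$, a contradiction. ∎

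## Appendix B. Proof of Lemma 4

Let $K$ be the fraction field of the internal series in $t$, and write $c_u=[h(u)]$. No degeneracy (a) holds, so specialization embeds $\mathbb F$ in $K$. The monomials become the powers $t^x$ with $x\in\Lambda=\mathbb Z+\mathbb Zn_1+\dots+\mathbb Zn_r$.

No degeneracy (b) holds, so taking values identifies $M=\mathbb F^X/\mathbb F\mathcal P$ with the $\mathbb F$-span of the $c_u$ in $K$. We must show that the specializations of $g_1,\dots,g_s$ are $K$-independent in
$$K\otimes_{\mathbb F}M=K^X/K\mathcal P.$$
We omit the hats from now on.

**Tails and pivots.** A *tail* is an infinite word in which every letter that occurs, occurs infinitely often. Every term is a finite word followed by a tail. Among the tails so obtained from our equations, choose $\theta_1,\dots,\theta_p$ whose forms are a basis of the span of all their forms in $U/M$. Then
$$g_i=f_i+\sum_j a_{ij}\langle\theta_j\rangle,\qquad f_i\in M,\quad a_{ij}\in\mathbb F.$$
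By $(\star)$, this also holds in $K\otimes M$.

The matrix $(a_{ij})$ has rank $s$. Indeed, an $\mathbb F$-combination of the $g_i$ with no tail part is an element of $M$ of value zero, and hence is zero.

Let $\mathcal O_j$ be the scale of the largest $|h(u)|$ with $u$ in $\theta_j$. The lengths of the images of the standard prefixes of $\theta_j$ are cofinal in $\mathcal O_j$. For $a\in K^\times$, define the *horizon* of $a\langle\theta_j\rangle$ as
$$\{x\in\Gamma:\ x\le v(a)+o\text{ for some }o\in\mathcal O_j\}.$$
Horizons are initial segments of $\Gamma$, so inclusion orders them totally.

Perform Gaussian elimination on the $g_i$ over $\mathbb F$, always pivoting on an entry of least horizon in its row. Each row then has a pivot entry $1$, in a column where all other rows have $0$. The pivot still has least horizon in its row: when an entry is eliminated, the entries added have horizons at least as large as its own.

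**The earliest horizon.** Suppose that $\sum_ib_ig_i=0$ in $K\otimes M$, the sum being over a nonempty set of rows with $b_i\in K^\times$. Choose a row $i_0$ for which $b_{i_0}$ times its pivot term has least horizon. Divide by $b_{i_0}$, so that $b_{i_0}=1$. This least horizon $H$ is then the initial segment generated by the scale $\mathcal O$ of the pivot tail of row $i_0$.

A term $a\langle\theta_j\rangle$ has horizon $H$ exactly when $\mathcal O_j=\mathcal O$ and $v(a)\in\mathcal O$. Let $J$ be the set of rows that attain $H$ after multiplication by $b_i$. For $i\in J$ we have $v(b_i)\in\mathcal O$.

Let $K_{\mathcal O}$ be the valuation ring of elements whose valuation is at least some element of $\mathcal O$. Its maximal ideal consists of the negligible elements. Put $\mathbb F_{\mathcal O}=\mathbb F\cap K_{\mathcal O}$. The field $\Bbbk$ generated by the $t^x$ with $x\in\Lambda\cap\mathcal O$ maps isomorphically onto the residue field of $\mathbb F_{\mathcal O}$. To compute a residue, keep in the numerator and the denominator only the exponents in the lowest coset modulo $\mathcal O$. Call a register $u$ *short* if $|h(u)|\in\mathcal O$.

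If a term has horizon strictly larger than $H$, we can cut its tail after a standard prefix and leave a remainder all of whose entries are negligible. For $i\in J$ this gives
$$g_i=f_i'+\sum_{j}a'_{ij}\langle\theta_j\rangle+\varepsilon_i.\tag{2}$$
Here $f_i'\in M$, the vector $\varepsilon_i\in K^X$ has negligible entries, and only tails of scale $\mathcal O$ remain. Their coefficients $a'_{ij}$ are the residues in $\Bbbk$ of the $a_{ij}$, the differences being absorbed in $\varepsilon_i$. The pivot entries and the zeros in the pivot columns are unchanged. Taking values shows that $f_i'\in K_{\mathcal O}$.

For $i\notin J$, cutting all the tails gives
$$g_i=t^{x_i}(f_i'+e_i),\tag{3}$$
where $x_i\in\Lambda$, $f'_i\in M$, the entries of $e_i\in K^X$ have nonnegative valuation, and $b_it^{x_i}$ is negligible. For $x_i$, take the least of the numbers $v(a_{ij})+|h(z_j)|$, where $z_j$ is the prefix cut from $\theta_j$. Taking values again shows that $f_i'\in K_{\mathcal O}$.

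**Claim.** *The residues of the $f_i'$ with $i\in J$ are $\Bbbk$-independent modulo the span of the residues of the $c_u$ with $u$ short.*

Suppose not. Then some nontrivial combination $\sum_{i\in J}\beta_if_i'$ over $\Bbbk$ is congruent to a $\Bbbk$-combination $f$ of such $c_u$. Taking values in (2), we find that
$$f+\sum_j\Big(\sum_{i\in J}\beta_ia'_{ij}\Big)\langle\theta_j\rangle$$
has negligible value. By Lemma 10, it vanishes formally modulo linear relations between the $c_u$. These relations lie in the span of $\mathcal P$, by genericity. So the displayed vector is zero in $U$. The coefficient of the pivot tail of row $i$ is $\beta_i$, which contradicts the independence of the tails in $U/M$. This proves the claim.

**Conclusion.** Let $N\subseteq M\cap K_{\mathcal O}$ be the $\mathbb F_{\mathcal O}$-module generated by all the $c_u$ and all the $f_i'$. A finitely generated torsion-free module over a valuation ring is free, so $N$ is free.

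By the claim, there is a $\Bbbk$-linear functional on the residue field of $K_{\mathcal O}$ with the following values:

- $1$ at $f_{i_0}'$;
- $0$ at $f_i'$, for $i\in J\setminus\{i_0\}$;
- $0$ at $c_u$, for every short $u$.

The induced map $N\to\Bbbk$ lifts to a linear map $\lambda:N\to\mathbb F_{\mathcal O}$, because $N$ is free. Since $N$ spans $M$, the map $\lambda$ extends $K$-linearly to $K\otimes M$.

If $\theta_j$ has scale $\mathcal O$, then $\lambda(\langle\theta_j\rangle)$ is negligible. Indeed, $\lambda(c_u)$ is negligible for short $u$, and the entries of $\langle\theta_j\rangle$ at the other registers are negligible. By (2), $\lambda(g_{i_0})$ has residue $1$, and $\lambda(b_ig_i)$ is negligible for the other $i\in J$. By (3), $\lambda(b_ig_i)$ is negligible for $i\notin J$.

Thus $\lambda(\sum_ib_ig_i)$ has residue $1$. This contradicts $\sum_ib_ig_i=0$. ∎

## Appendix C. Proofs of Lemmas 5 and 6

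Write $G=F_0+F_1+\dots+F_s$.

### C.1 Growth and clocks

Replacing $\sigma$ by $\sigma^q$ and a seed $w$ by $w\sigma(w)\cdots\sigma^{q-1}(w)$ does not change the infinite word. We allow a different power for each summand. So $F_i$ has its own morphism $\sigma_i$ and seed $w_i$, and we write $W^{(i)}$ for its infinite word. We keep only the letters that occur in $W^{(i)}$.

At *level* $n$, let $m_{i,u}$ and $c_{i,u}$ be the monomial and the value of $\sigma_i^n(u)$. Let $\pi_i$ and $P_i$ be those of $w_i\sigma_i(w_i)\cdots\sigma_i^{n-1}(w_i)$. These quantities form the *state* at level $n$, and the next state is a polynomial function of the current one. We have
$$F_i=P_i+\pi_i\sum_u\Phi_{i,u}\,c_{i,u},\tag{4}$$
where $\Phi_{i,u}$ is the $u$-entry of $\langle W^{(i)}\rangle$ computed with the monomials $m_{i,u}$.

Put $p_i(n)=\deg\pi_i$ and $b_i(n)=p_i(n+1)-p_i(n)$. Up to additive constants, $\deg c_{i,u}\le\deg m_{i,u}$ and $\deg P_i\le p_i$.

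We use the following standard consequence of Perron–Frobenius theory [6, 23]. After passing to a computable power, the degree of the monomial of $\sigma_i^n(z)$, for any nonempty word $z$, is asymptotic to $\gamma n^d\lambda^n$. The numbers $\gamma>0$ and $\lambda\ge1$ are computable and algebraic, $d\in\mathbb N$, and $(\lambda,d)$ does not depend on the weighting. Consequently, all $m_{i,u}$ have degree $O(b_i)$, and letters of degree $\Theta(b_i)$ occur infinitely often in $W^{(i)}$.

Let $(\lambda,d)$ be the pair belonging to $b_i$. We define an *order* $\nu$ and a *clock* $\alpha_i$.

- If $\lambda>1$, put $\nu=\infty$ and $\alpha_i=\log p_i$.
- If $\lambda=1$, then $p_i$ is eventually a rational polynomial of degree $\nu=d+1$. Put $\alpha_i=p_i^{1/\nu}$.

In both cases $b_i=\Theta(p_i^{1-1/\nu})$, and
$$\alpha_i(n)=a_in+d_i\log n+\text{const}+o(1),\qquad a_i>0.$$
For finite order, $d_i=0$ and $a_i^\nu\in\mathbb Q$.

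Two summands are *commensurable* if they have the same order, $a_i/a_j\in\mathbb Q$, and $d_i=d_j$. This can be confirmed by searching for powers that make the slopes equal.

### C.2 An approximation with a gap

Assume that all summands have the same order, and that they form $k$ commensurability classes. Take powers so that rationally related slopes become equal.

Then take a common power so that, among $1$ and the nonzero eigenvalues of the incidence matrices, no quotient of two distinct numbers is a root of unity. Restrict to levels at least $|A|$. The Skolem–Mahler–Lech theorem [20] says that a nonzero exponential polynomial with such bases has finitely many zeros in $\mathbb N$. So, as a function of the level, every integer combination of the exponents of the $m_{i,u}$ is constant or takes each value finitely often.

Give all summands of class $\kappa$ the same level $n_\kappa$. From now on, $\alpha_\kappa,a_\kappa,d_\kappa$ refer to a fixed member of that class. The *phase* of a tuple $(n_1,\dots,n_k)$ is
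$$\big(\alpha_\kappa(n_\kappa)-\alpha_1(n_1)\big)_\kappa .$$
There are arbitrarily large tuples of bounded phase. Fix a limit $\vartheta$ of phases of tuples tending to infinity.

Let $L$ be the block length $b_i$ of the fixed member of class $1$, and let $p=\min_ip_i$. Let $\mathfrak G$ be the group of monomial-valued functions of the tuple generated by $t$, the $S_j$ and the $m_{i,u}$. As the tuple tends to infinity and its phase tends to $\vartheta$, the ratio $\deg(\mu)/L$ has a limit $\omega(\mu)$ for each $\mu\in\mathfrak G$. The $\Phi_{i,u}$ are admissible for this weight.

For large tuples with phase near $\vartheta$, there is an integer $B$ such that $BL$ bounds all of
$$\deg F_0,\qquad \deg c_{i,u},\qquad p_i-p,\qquad \deg P_i-p.$$
Apply Lemma 9 to the $\Phi_{i,u}$ with $C=2B+5$. Let $A_{i,u}$ be the part of $Q\Phi_{i,u}$ of weight at most $D$, and put
$$\rho=Q\Big(F_0+\sum_iP_i\Big)+\sum_{i,u}\pi_iA_{i,u}c_{i,u},\qquad x=p+(D+2B+1)L.$$
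By (4), all sufficiently large tuples with phase sufficiently near $\vartheta$ satisfy
$$\deg\rho\le x,\qquad v(QG-\rho)\ge x+3L,\qquad -L\le\deg\mu\le DL\ \text{ for all monomials $\mu$ of }Q.\tag{5}$$
As in Lemma 10, it is enough to check this on a fixed long prefix of each $W^{(i)}$. By (1), **if $G=0$, then $\rho$ vanishes at all these tuples**.

Regard $\rho$ as a Laurent polynomial in the state variables, $t$ and the $S_j$. This ring is Noetherian by Hilbert's basis theorem [19]. Advancing the levels by $g\in\mathbb N^k$ defines an endomorphism $\Theta_g$ of it. Hence:

> (H) For any $g_1,\dots,g_j\in\mathbb N^k$ there is a $J$ with the following property. If $\rho$ vanishes at $\bar n+\sum_l e_lg_l$ for all $0\le e_l\le J$, then it does so for all $e_l\ge0$.

Indeed, the ideal generated by the corresponding images of $\rho$ is generated by finitely many of them.

### C.3 Proof of Lemma 5

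Here $k=1$. If $G=0$, then $\rho$ vanishes at all large levels. Conversely, suppose that it does. The monomials of $Q$ take pairwise distinct values at all large levels, so $Q\neq0$ there. Then (5) gives $v(G)\ge x+3L-DL\ge p$. Since $p$ tends to infinity, $G=0$.

The construction is effective. The weights are computable algebraic numbers, and a suitable $B$ is computed from the same asymptotics. Equality in $\mathfrak G$ amounts to zero tests for linear recurrence sequences. For given $D$ and $Q$, the gap condition involves finitely many monomials, so a suitable pair can be found by search.

Ideal membership is decidable [7]. We can therefore compute the first $J$ such that $\Theta_1^{J+1}\rho$ lies in the ideal generated by $\rho,\Theta_1\rho,\dots,\Theta_1^J\rho$. Then $G=0$ if and only if $\rho$ vanishes at some $J+1$ consecutive levels, all at least $|A|$. We search for such levels. ∎

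### C.4 Proof of Lemma 6

Assume that $G=0$ and that the summands are not pairwise commensurable. They come from only two words, $W_1$ and $W_2$, so at most two orders occur.

**Two orders.** Write $G=G_1+G_2$, where $G_2$ collects the summands of the smaller order $\nu_2$. We show that $G_2\in\mathbb F$.

Work in an ultrapower of $\mathbb N$. Apply the construction of C.2 to $G_1$ at a nonstandard tuple of bounded phase. This time, let $\mathfrak G$ be generated by the internal monomials at that tuple, with $\omega(\mu)$ the standard part of $\deg(\mu)/L$. Then $Q=\sum_\mu q_\mu\mu$ is a nonzero internal polynomial. The bounds (5) hold with $G_1$ in place of $G$. As $G_2=-G_1$, we obtain
$$\deg\rho\le x,\qquad v(QG_2+\rho)\ge x+3L.$$

Let $\mathcal O$ be the scale of $\lceil p^{1-1/\nu_2}\rceil$. Since $G_1$ has larger order, $L$ exceeds every element of $\mathcal O$. So $t^{-x}(QG_2+\rho)$ is negligible.

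For each monomial $\mu$ of $Q$ and each summand $F_i$ of $G_2$, choose the level $n$ with
$$p_i(n)\le x-\deg\mu<p_i(n+1).$$
We have $x-\deg\mu=\Theta(p)$, so $b_i(n)$ has scale $\mathcal O$. Expand $\mu F_i$ by (4) at this level. Then $t^{-x}(QG_2+\rho)$ is the sum of two parts:

- the terms $q_\mu\,\mu\pi_it^{-x}\sum_u\Phi_{i,u}c_{i,u}$, in which $\deg(\mu\pi_it^{-x})\in\mathcal O$;
- the Laurent polynomial $f=t^{-x}\big(\rho+\sum_{\mu,i}q_\mu\mu P_i\big)$.

The degree of $f$ is bounded above by a standard constant. Its valuation is at least some element of $\mathcal O$, because this holds for the other terms and for the total. After multiplication by a power of $t$ with exponent in $\mathcal O$, we can thus treat $f$ as the value of one extra letter.

Apply Lemma 10, using a separate copy of the alphabet for each pair $(\mu,i)$. The whole expression vanishes formally, modulo finitely many linear relations between the values of the letters. These relations hold at almost every coordinate of the ultrapower, and so do the finitely many multiplicative relations that present the group of monomials involved. At such a coordinate, all letters have monomials of positive degree, so the formal sums converge $t$-adically.

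Hence $QG_2+\rho=0$ and $Q\ne0$ at some coordinate. This gives $G_2\in\mathbb F$.

**One order.** Now there are $k\ge2$ classes. Let $Z$ be the set of tuples at which $\rho$ vanishes. We first show that $Z$ contains a set $\bar n+e\mathbb N^k$ with $e\geq1$. By (H), it suffices to find in $Z$ arbitrarily large boxes with a fixed step $e$. There are two cases.

*Case 1: the numbers $1/a_\kappa$ are linearly independent over $\mathbb Q$.* This always holds for finite order. Indeed, by Besicovitch's theorem [5], positive real $\nu$th roots of rationals with pairwise irrational ratios are linearly independent. It also holds for infinite order when $a_1/a_2$ is irrational, since then $k=2$.

For $\epsilon>0$, let $\mathfrak a_\epsilon$ be the ideal of Laurent polynomials that vanish at all but finitely many tuples with phase within $\epsilon$ of $\vartheta$, in the maximum norm. These ideals grow as $\epsilon$ decreases. So we can fix $\epsilon$ such that $\mathfrak a_{2\epsilon}=\mathfrak a_\epsilon=:\mathfrak a$ and $\rho\in\mathfrak a$.

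Call $g\in\mathbb N^k$ *balanced* if $|a_\kappa g_\kappa-a_1g_1|<\epsilon/2$ for all $\kappa$. Adding a balanced vector changes the phase of a large tuple by less than $\epsilon$. Therefore
$$\Theta_g(\mathfrak a)=\Theta_g(\mathfrak a_{2\epsilon})\subseteq\mathfrak a_\epsilon=\mathfrak a.$$

By Dirichlet's approximation theorem, there are infinitely many balanced vectors. Their directions converge to that of $(1/a_\kappa)_\kappa$, which lies in no rational hyperplane. So they include a basis $g^1,\dots,g^k$ of $\mathbb Q^k$.

Choose a tuple $\bar n$ at which a finite generating set of $\mathfrak a$ vanishes. Then $Z$ contains $\bar n+\mathbb Ng^1+\dots+\mathbb Ng^k$. This cone contains arbitrarily large boxes of step $e=|\det(g^1,\dots,g^k)|$.

*Case 2: the order is infinite, $k=2$, $a_1=a_2$ and $d_1\neq d_2$.* Number the classes so that $d_1>d_2$. On the diagonal $(n,n+j)$, the nontrivial coordinate of the phase is
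$$a_1j+d_2\log(n+j)-d_1\log n+\text{const}+o(1).$$
For large $j$, this starts above the corresponding coordinate of $\vartheta$ and tends to $-\infty$ as $n$ grows. The crossing occurs at a value of $n$ that tends to infinity with $j$, and the increments of the phase there tend to zero.

So, for any fixed $J$, every diagonal with $j$ large enough has $J+1$ consecutive tuples in $Z$. By (H) for the vector $(1,1)$, all but finitely many tuples of each such diagonal lie in $Z$. Hence $Z$ contains arbitrarily large boxes of step $1$.

*Rationality.* In both cases, $Z$ contains some $\bar n+e\mathbb N^k$. In this set, fix $n_k,\dots,n_2$ in turn, so that distinct monomials of $Q$ remain distinct functions of the remaining levels. By the Skolem–Mahler–Lech property, each choice excludes only finitely many values. The monomials of $Q$ then take pairwise distinct values for all large $n_1$.

Pass to an infinite set of values of $n_1$ on which the difference of the degrees of any two monomials of $Q$ is constant or tends to $\pm\infty$. Let $\mu$ be a monomial of $Q$ of least degree. Write $o(1)$ for series whose valuation tends to infinity with $n_1$. Then
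$$Q/\mu=Q_0+o(1),$$
where $Q_0$ is a nonzero polynomial in $t$ over $\mathbb Q(S_1,\dots,S_r)$. It may depend on $n_1$, but its degree is bounded.

Divide the equality $\rho=0$ by $\mu$. Each monomial of $A_{i,u}$ is a monomial of $Q$ times the monomial of a prefix of $W^{(i)}$.

- A summand of class $1$ contributes $Q_0F_i+o(1)$, because $P_i$ converges to $F_i$ and $\deg\pi_i$ tends to infinity.
- The other summands have fixed levels. Together with $F_0$, they contribute a polynomial of bounded degree plus $o(1)$.

Let $H$ be the sum of the summands of class $1$. We have shown that there is a bound $d$ with the following property. For every $j$, there are polynomials $Q_0\ne0$ and $R_0$ over $\mathbb Q(S_1,\dots,S_r)$, of degree at most $d$, with $v(Q_0H-R_0)\ge j$.

For each $j$, the pairs $(Q_0,R_0)$ of degree at most $d$ that satisfy this inequality form a finite-dimensional vector space. These spaces decrease with $j$, so they stabilize. Hence $Q_0H=R_0$ for some pair with $Q_0\neq0$, and $H\in\mathbb F$. Since $k\ge2$, class $1$ is a nonempty proper subset of the summands. ∎
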